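# Local acyclicity and quantum $\mathscr A=\mathscr U$ for simple groups and moduli of local systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected simple group and $\Sigma$ an unpunctured surface with at least two marked points. We prove that the cluster algebra of the moduli space of decorated $G$-local systems on $\Sigma$ is locally acyclic, and that each of its quantizations equals its upper cluster algebra over $\mathbb Z[q^{\pm1/2}]$. We also prove, uniformly in all types, that Lusztig's integral form of $\mathcal O_q(G)$ is a quantum cluster algebra. Both results rest on a partition of unity by quantum minors.

## 1. Introduction

Let $G$ be a simply connected simple complex algebraic group, and put $\mathbb A=\mathbb Z[q^{\pm1/2}]$. Fomin and Zelevinsky conjectured that $\mathbb C[G]$ is a cluster algebra, and Oya [O] proved this outside type $F_4$. His motivating application was the moduli space $\mathcal A_{G,\Sigma}$ of decorated twisted $G$-local systems on a marked surface. This space has a cluster structure and a quantization [FG1, GS]. In both settings the basic question is whether the cluster algebra $\mathscr A$ equals the upper cluster algebra $\mathscr U$.

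In this paper a *marked surface* is compact, connected and oriented, with nonempty boundary. Its marked points lie on the boundary and meet every boundary component. A disc must have at least three marked points.

**Theorem A.** *Let $G$ be of any type, and let $\Sigma$ have at least two marked points. Let $B$ be the principal part of an exchange matrix of $\mathcal A_{G,\Sigma}$. Invert the frozen variables.*

1. *Every cluster algebra of geometric type with principal part $B$ is locally acyclic. In particular $\mathscr A=\mathscr U$ over $\mathbb Z$.*
2. *For every quantum seed with principal part $B$, we have $\mathscr A=\mathscr U$ over $\mathbb A$. This algebra is finitely generated and Noetherian, and its quotient by $q^{1/2}-1$ is the classical cluster algebra.*

**Theorem B.** *For every $G$, Lusztig's integral form $\mathcal O_q(G)_{\mathbb A}$ equals the Berenstein–Zelevinsky quantum cluster algebra over $\mathbb A$, with frozen variables not inverted. In particular $\mathbb Z[G]$ is a cluster algebra.*

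### Previous results

**Surfaces.** Muller proved local acyclicity and quantum $\mathscr A=\mathscr U$ for $SL_2$ [M1, M3]. For discs and general $G$, local acyclicity follows from [CGGLSS, GLS], and quantum $\mathscr A=\mathscr U$ from [Q2]. See [CHW, IO] for recent work on discs.

Ishibashi, Oya and Shen [IOS] proved classical $\mathscr A=\mathscr U$ over $\mathbb C$ for the surfaces of Theorem A, when $G$ has a minuscule representation. The input needed for the other types is in [O, DD]. That argument uses the commutative moduli space, and gives neither local acyclicity nor the quantum equality.

For $\mathfrak{sl}_3$, Ishibashi and Yuasa [IY] conjectured that the localized skein algebra and the quantum algebras $\mathscr A$ and $\mathscr U$ all coincide. Theorem A proves the equality $\mathscr A=\mathscr U$ of this conjecture, in all types. To our knowledge, local acyclicity and the quantum equality were open for general surfaces for every $G\ne SL_2$.

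**Groups.** Qin–Yakimov [QY] and Oya–Qin–Yakimov [OQY] proved that $\mathcal O_q(G)_{\mathbb A}=\mathscr U$. Equality with $\mathscr A$ was known over $\mathbb A$ in types $A,B,C,D,E_6,E_7$ [OQY]. In the other types it was known over the following rings.

| Type | Classical | Quantum |
|---|---|---|
| $G_2$ | $\mathbb Z[1/2]$ [OQY] | $\mathbb A[(q^2+1)^{-1}]$ [OQY] |
| $F_4$ | $\mathbb C$ [DD] | $\mathbb Q(q^{1/2})$ [D] |
| $E_8$ | $\mathbb Z$ [OQY] | $\mathbb Q(q^{1/2})$ [OQY] |

Theorem B removes all these restrictions, with no case analysis. Fei and Liu [FL] recently identified the common triangular basis of $\mathcal O_q(G)$, which contains the cluster monomials, with its upper global basis up to powers of $q$. Together with their result, Theorem B gives the Fomin–Zelevinsky conjecture for $G$ in integral quantum form.

We do not treat punctures, surfaces with a single marked point, or skein algebras. Nor do we claim that generalized minors alone generate $\mathcal O_q(G)_{\mathbb A}$.

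### Method

The key identity is
$$1\in\sum_{w\in W}\mathscr A\,\Delta_{w\rho,\rho}^{\,n}\qquad\text{for all }n\ge1. \tag{1}$$
It reflects the covering of the flag variety by Weyl translates of the big cell, whose quantum version for generic $q$ goes back to Joseph. The difficulty is to find the coefficients *inside the cluster algebra over $\mathbb A$*. We do this by reducing to finite fields, where powers of minors become central. We then transplant (1) to a surface and use it to cut the surface, following Muller's strategy for $SL_2$.

## 2. Two lemmas on cluster algebras

A seed has an index set $J$, a mutable subset $K$, and a $J\times K$ matrix $\tilde B=(b_{jk})$ with skew-symmetrizable principal part. Each frozen index is declared either *polynomial* or *invertible*.

A quantum seed [BZ] also has an integral skew form $\Lambda$ with $\tilde B^T\Lambda=(D\ \,0)$, where $D$ is positive diagonal. In particular $\tilde B$ has full rank. Its torus $\mathcal T$ has the $\mathbb A$-basis $X^a$, $a\in\mathbb Z^J$, with $X^aX^b=q^{\Lambda(a,b)/2}X^{a+b}$. Changing the signs of both $\tilde B$ and $\Lambda$ amounts to replacing $q$ by $q^{-1}$, so we ignore overall signs.

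Let $\mathcal P$ be the subtorus on the invertible frozen variables. We count frozen variables as cluster variables. The algebra $\mathscr A$ is generated by $\mathcal P$ and all cluster variables. The algebra $\mathscr U$ consists of the elements that are Laurent in every seed, with nonnegative exponents at the polynomial frozen indices. The Laurent phenomenon gives $\mathscr A\subset\mathscr U$.

To *freeze* a set $S$ of indices in a seed is to declare them invertible frozen. Write $\mathscr A_S,\mathscr U_S$ for the resulting algebras, and put $\delta_S=\prod_{j\in S}x_j$. Then $\mathscr U\subset\mathscr U_S$, and each $x_j$ with $j\in S$ $q$-commutes with the generators of $\mathscr A_S$. Hence
$$\mathscr A_S=\mathscr U_S,\quad f\in\mathscr U\quad\Longrightarrow\quad \delta_S^nf,\ f\delta_S^n\in\mathscr A\ \text{ for }n\gg0. \tag{2}$$

A classical cluster algebra is *locally acyclic* if its spectrum is covered by acyclic freezings satisfying $\mathscr A_S=\mathscr A[\delta_S^{-1}]$. This implies $\mathscr A=\mathscr U$ [M1, M2].

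Call a skew-symmetrizable matrix $B$ **good** if every seed with principal part $B$ and with all frozen variables invertible satisfies the following:

- in the classical case, $\mathscr A$ is locally acyclic;
- in the quantum case, $\mathscr A=\mathscr U$, and this algebra is finitely generated and Noetherian.

Goodness is invariant under mutation.

**Lemma 2.1** (after Muller). *Let $B$ be given, together with finitely many mutation sequences and sets $S_w$ of mutable indices in the resulting matrices. Suppose that deleting $S_w$ leaves a good matrix, for each $w$. Suppose also that every seed as above admits a finitely generated subalgebra $R\subset\mathscr A$ with*
$$1\in\sum_wR\,\delta_w^n\quad\text{for all }n\ge 1,\qquad \delta_w=\delta_{S_w}.$$
*Then $B$ is good.*

*Proof.* Write $\mathscr A_w=\mathscr A_{S_w}$. By hypothesis $\mathscr A\subset\mathscr U\subset\mathscr A_w=\bigcup_n\delta_w^{-n}\mathscr A$. In the classical case these localizations cover $\operatorname{Spec}\mathscr A$, and their acyclic covers combine to give one for $\mathscr A$.

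In the quantum case, enlarge $R$ to contain $\mathcal P$, the variables indexed by each $S_w$, and finitely many cluster variables generating each $\mathscr A_w$ over its frozen torus. For $f\in\mathscr U$ and large $n$ we have $\delta_w^nf\in R$ for all $w$. Hence $f\in\sum_w R\delta_w^nf\subset R$, and $R=\mathscr A=\mathscr U$.

Suppose that left ideals $\mathfrak a\subset\mathfrak b$ of $\mathscr A$ have the same extension to every $\mathscr A_w$. For $f\in\mathfrak b$ and large $n$, all $\delta_w^nf$ lie in $\mathfrak a$, so $f\in\mathfrak a$. Thus $\mathscr A$ is left Noetherian. The bar anti-involution shows that it is right Noetherian. ∎

The next lemma is a variant of Qin's correction technique [Q1] in which frozen vertices may be glued together.

Let $\mathsf s$ be a quantum seed with connected principal part and no invertible frozen variables. Let $\mathsf s^\sharp$ be a classical or quantum seed with mutable set $K^\sharp\supset K$ and with all frozen variables invertible. Suppose that $\pi:J\to K^\sharp$ is the identity on $K$, maps $J\setminus K$ into $K^\sharp\setminus K$, and satisfies
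$$b^\sharp_{jk}=\sum_{u\in\pi^{-1}(j)}b_{uk}\qquad(j\in K^\sharp,\ k\in K). \tag{3}$$
A cluster variable $x$ of $\mathsf s$, specified by a mutation sequence and an index $u$, has a counterpart $x^\sharp$, specified by the same sequence and the index $\pi(u)$. We extend this notation to ordered products.

**Lemma 2.2.** *Let $m_\alpha$ be ordered products of cluster variables of $\mathsf s$ with $1\in\sum_\alpha\mathbb A\,m_\alpha$. Then $1\in\sum_\alpha R_0\,m_\alpha^\sharp$, where $R_0$ is generated by $\mathcal P^\sharp$ and the initial variables of $\mathsf s^\sharp$.*

*Proof.* By connectedness, $D^\sharp|_K=cD$ for some rational $c$. Put $c=0$ if $\mathsf s^\sharp$ is classical. We may adjoin rational powers of $q$, since $\mathbb A$ is a direct summand of the $\mathbb A$-module $\mathbb Z[q^{\mathbb Q}]$. Write $\doteq$ for equality up to such a power.

For $n\in\mathbb Z^K$ put $Y^n=X^{\tilde Bn}$. Since $\tilde B$ has full rank, the assignments $q\mapsto q^c$ and $Y^n\mapsto X^{\tilde B^\sharp n}$ define a ring homomorphism $\phi$ on the span of the $Y^n$.

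Apply the separation formula [FZ, Corollary 6.3; T, Theorem 5.3] to both seeds, treating all indices outside $K$ as frozen. It gives
$$x\doteq X^gF,\qquad x^\sharp\doteq X^{g^\sharp}\phi(F),\qquad g|_K=g^\sharp|_K,$$
where $F$ is the quantum $F$-polynomial in the $Y^n$. For non-frozen $x$ and $u\notin K$ it also gives
$$g_u=-\min_n\sum_{k\in K}b_{uk}n_k,$$
where $n$ runs over the exponents of the classical $F$-polynomial. The same formula holds for $g^\sharp$ and $b^\sharp$. By (3) and superadditivity of the minimum,
$$\sum_{u\in\pi^{-1}(j)}g_u\ \ge\ g_j^\sharp\qquad(j\in K^\sharp). \tag{4}$$
This holds trivially for frozen $x$ too.

The commutation factor of $X^g$ and $Y^n$ depends only on $D$, $n$ and $g|_K$. So for an ordered product $m$ we again have $m\doteq X^gH$ and $m^\sharp\doteq X^{g^\sharp}\phi(H)$, where $H$ is in the span of the $Y^n$ and (4) holds.

Grade $\mathcal T$ by $\mathbb Z^J/\tilde B\mathbb Z^K$, and discard the $m_\alpha$ of nonzero degree from the given relation. Each remaining $m$ has $g=\tilde Bn$ for some $n$, and then
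$$\phi(m)\doteq X^{\tilde B^\sharp n-g^\sharp}\,m^\sharp.$$
By (3) and (4), this exponent is nonnegative at every mutable index. Applying $\phi$ to the relation proves the lemma. ∎

## 3. Seeds attached to words

Let $(a_{ij})_{i,j\in I}$ be a Cartan matrix of finite type, possibly decomposable, with $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$ and $d_ia_{ij}=d_ja_{ji}$. A *word* is a sequence of letters $i$ (of sign $+1$) and $\bar i$ (of sign $-1$), with $i\in I$.

Draw one horizontal line, called a *level*, for each $i\in I$. Each letter $i$ or $\bar i$ cuts level $i$. The resulting segments are the vertices, and those on level $i$ have weight $d_i$. A segment is *inner* if it reaches neither end of the picture.

Consider a letter of level $i$ and sign $\varepsilon$. Let $l,r$ be the segments to its left and right, and let $s_j$ be the segment passing it on level $j\neq i$. The letter contributes the entries
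$$b_{rl}=\varepsilon,\qquad b_{rs_j}=\varepsilon a_{ij}/2,\qquad b_{ls_j}=-\varepsilon a_{ij}/2.$$
In Section 5 some letters will also carry an *extra vertex* $e$ of weight $d_i$, which contributes
$$b_{le}=b_{er}=\varepsilon.$$
Transposed entries are determined by $d_ub_{uv}=-d_vb_{vu}$. Summing over the letters of a word $\mathbf s$ gives the usual matrix $Q(\mathbf s)$ of [BFZ, FG2, SW]. Let $B(\mathbf s)$ be its restriction to the inner segments.

**Lemma 3.1.** *Swap two adjacent letters of opposite signs, each keeping its extra vertex if it has one. If their levels differ, the matrix is unchanged. Otherwise it is mutated at the segment between them.*

*Proof.* Take $\bar i$ and $j$ with $i\ne j$. In either order, their total contribution between the two levels is $b_{l_il_j}=a_{ij}/2$, $b_{r_ir_j}=-a_{ij}/2$ and $b_{l_ir_j}=b_{r_il_j}=0$.

For $\bar i\,i$, let $l,c,r$ be the three segments on level $i$. Column $c$ has the entries
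$$b_{lc}=b_{rc}=1,\qquad b_{s_jc}=a_{ji},\qquad b_{ec}=-1, \tag{5}$$
where $e$ is either extra vertex. Mutation at $c$ negates row and column $c$. It adds $-a_{ij}$ to $b_{ls_j}$ and $b_{rs_j}$, adds $1$ to $b_{le}$ and $b_{re}$, and changes the transposed entries accordingly. The result is the contribution of $i\,\bar i$. ∎

The next proposition is essentially known [GY, SW, Q2]. We prove it in the generality that we need.

**Proposition 3.2.** *Consider a quantum seed whose mutable indices are the inner segments of $\mathbf s$, and whose polynomial frozen indices are the segments reaching the right end but not the left. Assume that its exchange matrix agrees with $Q(\mathbf s)$ in these rows. The invertible frozen rows and the compatible form $\Lambda$ are arbitrary. Then $\mathscr A=\mathscr U$, and this algebra is finitely generated and Noetherian.*

*Proof.* The sign of the first letter affects only entries involving segments that reach the left end. So we may change this sign freely. By repeatedly swapping the first barred letter to the front and removing its bar, we may assume that $\mathbf s=(i_1,\dots,i_n)$ is unbarred.

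Let $k$ denote the segment starting at the $k$-th letter, and let $k^-$ be the previous letter on its level. Put $\gamma_k=e_k-e_{k^-}\in\mathbb Z^n$, omitting $e_{k^-}$ if $k^-$ does not exist. Order $\mathbb Z^n$ lexicographically, with the last coordinate most significant. This well-orders $C=\sum_k\mathbb N\gamma_k$.

Write a nonzero $f\in\mathcal T$ as $\sum_{a\in\mathbb Z^n}p_aX^a$ with $p_a\in\mathcal P$. Let $\deg f$ be the largest $a$ that occurs. Call $f$ *monic* if its coefficient is a unit.

*Step 1: for each $k$ there is a monic cluster variable $z_k$ of degree $\gamma_k$.* We pass successively through the words
$$(i_p,\dots,i_n,\bar i_{p-1},\dots,\bar i_1),\qquad p=1,\dots,n,$$
by barring the first letter and swapping it to the right. For $k\geq p$, let $x_k^{(p)}$ be the variable on the segment starting at the letter $i_k$. We claim that it is monic of degree $\sum\gamma_j$, summed over $p\le j\le k$ with $i_j=i_k$.

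This is clear for $p=1$. If $i_k\ne i_p$, then $x_k^{(p+1)}=x_k^{(p)}$. If $i_k=i_p$ and $k>p$, then (5) gives
$$x_{k^-}^{(p)}\,x_k^{(p+1)}=c\,x_{k^-}^{(p+1)}x_k^{(p)}+c'M.$$
Here $c,c'$ are units of $\mathcal P$, we set $x_p^{(p+1)}=1$, and $M$ is a monomial in the $x_j^{(p)}$ with $j<k$. Inductively, the first term on the right has the larger degree, and the claim follows. Take $z_k=x_k^{(k)}$.

*Step 2: degrees lie in $C$.* Let $\mathcal T_k$ be the torus obtained by mutating at $k$, with new variable $x_k'$. Let $\mathcal T^{(k)}$ be the subtorus of $\mathcal T$ omitting $x_k$. By [BZ, §5],
$$\mathcal T\cap\mathcal T_k=\bigoplus_{m\ge0}\mathcal T^{(k)}x_k^m\ \oplus\ \bigoplus_{m>0}\mathcal T^{(k)}(x'_k)^m. \tag{6}$$
Let $\mathscr U^1\supset\mathscr U$ consist of the elements of $\mathcal T\cap\bigcap_k\mathcal T_k$ with nonnegative exponents at the polynomial frozen indices. We show by induction on $n$ that $\deg f\in C$ for nonzero $f\in\mathscr U^1$.

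Write $f=hx_n^d+(\text{lower powers of }x_n)$, where $d\ge0$ and $h\neq0$ is free of $x_n$. If $n^-$ does not exist, no exchange relation involves $x_n$, and we apply induction to $h$.

Otherwise $k=n^-$ is the only mutable neighbour of $n$, and $b_{nk}=1$. By (6), $h\in\mathcal T_j$ for all mutable $j\ne k$. Since $(x_k')^m$ has terms of $x_n$-degree both $0$ and $m$, equation (6) also shows that $x_k^{-m}$ can occur in $f$ only for $m\le d$. Hence $hx_k^d$ belongs to $\mathscr U^1$ for the word $(i_1,\dots,i_{n-1})$. Therefore
$$\deg f=\deg(hx_k^d)+d\gamma_n\in C.$$

*Step 3.* Subtracting leading terms shows that the monomials $z_1^{c_1}\cdots z_n^{c_n}$ form a $\mathcal P$-basis of $\mathscr U^1$. So $\mathscr A=\mathscr U=\mathscr U^1$, and this algebra is finitely generated. Its associated graded ring for the well-ordered degree filtration is a skew polynomial ring over $\mathcal P$. Hence it is Noetherian. ∎

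**Corollary 3.3.** *$B(\mathbf s)$ is good for every word $\mathbf s$.*

*Proof.* As above, we may take $\mathbf s$ unbarred. Then $B(\mathbf s)$ is the principal part of a seed of a double Bott–Samelson cell, which is a special case of a braid variety. These cluster algebras are locally acyclic [CGGLSS, §§4, 7]; see also [GLS]. The covers used there come from exchange relations at sinks or sources of the mutable quiver, so they are valid over $\mathbb Z$ with arbitrary frozen rows.

Now take a quantum seed with principal part $B(\mathbf s)$. Adjoin the polynomial frozen rows required by Proposition 3.2, with new central variables $t=(t_i)$. This means extending $\Lambda$ by zero, which preserves compatibility. Let $\widehat{\mathscr A}$ be the new cluster algebra. Setting $t=1$ maps it onto $\mathscr A$, so $\mathscr A$ is finitely generated and Noetherian.

Since $\tilde B$ has full rank, the new rows equal $L\tilde B$ for a rational matrix $L$, with common denominator $d$ say. The homomorphism $X^a\mapsto X^at^{La}$ sends each $x'_k$ to the corresponding variable of the new seed times a monomial in $t^{\pm1/d}$. By (6) and Step 3, it maps $\mathscr U$ into $\widehat{\mathscr A}[t^{\pm1/d}]$. Setting $t^{1/d}=1$ gives $\mathscr U\subset\mathscr A$. ∎

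## 4. The group

Let $U_{\mathbb A}$ be the divided power form of $U_q(\mathfrak g)$. Let $\mathcal O=\mathcal O_q(G)_{\mathbb A}$ be the algebra of matrix coefficients that are integral on $U_{\mathbb A}$. Put $N=\ell(w_0)$ and $\rho=\sum_i\varpi_i$.

Let $V_{\mathbb A}(\lambda)$ be the span of the canonical basis of the simple module $V(\lambda)$, and let $\eta_{w\lambda}$ be its extremal basis vectors. Write $c(f,\eta)$ for the matrix coefficient $u\mapsto f(u\eta)$. The quantum minors are $\Delta_{u\lambda,v\lambda}=c(\eta_{u\lambda}^*,\eta_{v\lambda})$. They satisfy $\Delta_{u\rho,v\rho}=\prod_i\Delta_{u\varpi_i,v\varpi_i}$.

A *double reduced word* is a shuffle of an unbarred and a barred reduced word of $w_0$. Its Berenstein–Zelevinsky seed has the inner columns of $Q(\mathbf s)$ as exchange matrix, and the end segments are polynomial frozen.

A *section* is the set of segments meeting a vertical line that avoids the letters. Its variables are the minors $\Delta_{u\varpi_i,v\varpi_i}$, $i\in I$. Here $u$ is the product of the barred letters to the left of the line, and $v^{-1}$ is the product of the unbarred letters to its right. Every pair $(u,v)\in W^2$ occurs for some double reduced word.

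We use the following known facts.

- **(G1)** Swaps and braid moves are realized by sequences of mutations at inner segments. These transform the whole matrix $Q(\mathbf s)$ into $Q(\mathbf s')$, and one Berenstein–Zelevinsky seed into the other [FG2; SW, §3; QY].
- **(G2)** For these seeds, $\mathcal O=\mathscr U$ [OQY].
- **(G3)** $\mathcal O$ is finitely generated, and $\mathcal O\otimes_{\mathbb A}k$ is a domain for every field $k$ over $\mathbb A$ [OQY, §2.3].

In this section $\mathscr A\subset\mathcal O$ is the cluster algebra of these seeds.

**Lemma 4.1.** *Let $u,v\in W$, $\delta=\Delta_{u\rho,v\rho}$ and $f\in\mathcal O$. Then $\delta^nf$ and $f\delta^n$ lie in $\mathscr A$ for $n\gg0$.*

*Proof.* Freeze a section belonging to $(u,v)$. Segments strictly to its left do not interact with segments strictly to its right. Reverse the left subword and change all its signs, which preserves its matrix. The two subwords now form one word for the direct sum of two copies of the Cartan matrix, with the frozen section at the left end. Proposition 3.2 applies, and (2) and (G2) finish the proof. ∎

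Fix $v\in\{e,w_0\}$. Put $\delta_w=\Delta_{w\rho,v\rho}$ and
$$S_m=S_m^v=\{c(f,\eta_{v(m\rho)}) : f\in V_{\mathbb A}(m\rho)^*\}.$$
This is a free $\mathbb A$-module of finite rank. It is a direct summand of $\mathcal O$: each canonical basis vector has the form $u\eta_{v(m\rho)}$ with $u\in U_{\mathbb A}$, and evaluation at these elements $u$ gives a splitting.

We need the following form of standard monomial theory.

**Lemma 4.2.** *We have $S_m=S_1^m$. Moreover, $S_m$ is spanned by ordered products consisting of at most $N+1$ powers $\delta_w^a$ and at most $N$ further factors from $S_1$.*

*Proof.* By [Lu, §27.3], $V_{\mathbb A}(\rho)^{\otimes m}$ has a canonical basis $b_1\diamond\cdots\diamond b_m$, which is unitriangular with respect to the pure tensors $b_1\otimes\cdots\otimes b_m$. By [Lu, 27.1.7], the canonical basis of the Cartan component $V(m\rho)$ is a subset of it. This subset is indexed by the highest connected component $\mathcal C$ of the tensor product crystal.

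A principal submatrix of a unitriangular matrix is unitriangular. So the restrictions of $b_1^*\otimes\cdots\otimes b_m^*$, for $(b_1,\dots,b_m)\in\mathcal C$, form a basis of $V_{\mathbb A}(m\rho)^*$. Since $\eta_{v(m\rho)}=\eta_{v\rho}^{\otimes m}$, we get $S_m=S_1^m$, with basis
$$c(b_1^*,\eta_{v\rho})\cdots c(b_m^*,\eta_{v\rho}),\qquad(b_1,\dots,b_m)\in\mathcal C.$$

Now realize the crystals by Lakshmibai–Seshadri paths, so that tensor product is concatenation [Li, K]. The elements of $\mathcal C$ are the concatenations that are Lakshmibai–Seshadri paths of shape $m\rho$. The successive directions of such a path form a strict chain in the Bruhat order, so it has at most $N$ turning points.

A piece $b_j$ with no interior turning point is a straight path to some $w\rho$, and it contributes the factor $\delta_w$. Between two consecutive turning points, $w$ is constant. ∎

**Proposition 4.3.** *Fix $n\ge1$. For all sufficiently divisible $m$,*
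$$S_m=M_m:=\sum_{w\in W}(S_{m-n}\cap\mathscr A)\,\delta_w^n.$$
*In particular $S_m\subset\mathscr A$ for such $m$.*

*Proof.* Let $\mathfrak m$ be a maximal ideal of $\mathbb A$. The field $k=\mathbb A/\mathfrak m$ is finite, so there is $\ell\ge n$ with $q^\ell=1$ in $k$.

*The elements $\delta_w^\ell$ are central in $\mathcal O\otimes k$.* Choose a seed of minors in which $\delta_w$ is a monomial. Then $\delta_w^\ell$ commutes over $k$ with all variables of that seed. For $f\in\mathcal O$, (G2) gives a monomial $X^a$, with $a\ge0$, such that $X^af$ is a polynomial in these variables. Hence $X^a[\delta_w^\ell,f]=0$ over $k$. Each minor is nonzero over $k$, since it takes the value $1$ on some element of $U_{\mathbb A}$. By (G3), $[\delta_w^\ell,f]=0$.

*We have $S_m=M_m+\mathfrak mS_m$ for large $m$.* By Lemma 4.2 and centrality, $S_m\otimes k\subset\mathcal O\otimes k$ is spanned by elements $zf$. Here $z$ is a monomial in the $\delta_w^\ell$, and $f\in S_j$ with $j\le(N+1)\ell+N$.

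These finitely many modules $S_j$ have finite rank. So Lemma 4.1 gives a single $a$ such that $f\delta_w^{a\ell}\in\mathscr A$ for all such $f$ and all $w$. If $m$ is large, each $z$ has the form $z'\delta_w^{(a+1)\ell}$ for some $w$, with $z'$ again a monomial. Then, over $k$,
$$zf=\bigl(z'\cdot f\delta_w^{a\ell}\cdot\delta_w^{\ell-n}\bigr)\,\delta_w^n,$$
and the right side is the image of an element of $M_m$.

*Passage to $\mathbb A$.* Let $Z_m\subset\operatorname{Spec}\mathbb A$ be the support of the finitely generated module $S_m/M_m$. It is closed. By Nakayama's lemma, each maximal ideal lies outside $Z_m$ for all large $m$.

We have $M_m^j\subset M_{jm}$ and $S_m^j=S_{jm}$, so $Z_{jm}\subset Z_m$. The decreasing sequence $Z_{m!}$ therefore stabilizes. Its limit is a closed set containing no maximal ideal, so it is empty. ∎

**Proof of (1) and Theorem B.** Fix $n$, and choose $m$ for which Proposition 4.3 holds for both $v=e$ and $v=w_0$. Let $\xi$ and $\eta$ be the lowest and highest basis vectors of $V=V(m\rho)$.

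Since $V$ is self-dual, there is an invariant functional $\beta$ on $V\otimes V$ with $\beta(\xi\otimes\eta)=1$. It is integral, because $U_{\mathbb A}(\xi\otimes\eta)=V_{\mathbb A}\otimes V_{\mathbb A}$ [Lu, §23.3]. Therefore
$$1=c(\beta,\xi\otimes\eta)\in S_m^{w_0}S_m^e\subset\sum_w\mathscr A\,\Delta_{w\rho,\rho}^n.$$
This proves (1).

Given $f\in\mathcal O$, use Lemma 4.1 to choose $n$ with $\Delta_{w\rho,\rho}^nf\in\mathscr A$ for all $w$. Multiplying (1) on the right by $f$ gives $f\in\mathscr A$. So $\mathcal O=\mathscr A$. Setting $q^{1/2}=1$ gives the statement for $\mathbb Z[G]$. ∎

## 5. Surfaces

### 5.1. The Goncharov–Shen matrices

We recall the construction of [GS]; see also [IOS]. Each edge of an ideal triangulation carries $|I|$ vertices. They are indexed by $I$ once one end of the edge is declared to be the top. Choosing the other end replaces $i$ by $i^*$, where $\alpha_{i^*}=-w_0\alpha_i$.

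In each triangle choose an apex, drawn at the top, and a reduced word $\mathbf i=(i_1,\dots,i_N)$ of $w_0$. The triangle carries $Q(\mathbf i)$, whose end segments are the vertices of its left and right sides.

The vertices of the base are extra vertices in the sense of Section 3. They are attached to the $|I|$ letters for which $s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ is a simple root. There are also entries $\pm a_{ij}/2$ between base vertices. These entries and the labelling of the base depend only on $\mathbf i$, and we will not need their precise form.

The matrix of the surface is obtained by amalgamation: identify the vertices along common edges and add the entries. We use one theorem about this construction.

- **(GS)** The matrices of a triangle for different choices of apex and reduced word are related by mutations at its interior vertices, with the vertices on its sides fixed [GS].

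A half-turn of the picture reverses a word, changes its signs and applies $*$. It preserves the matrix. So a triangle drawn with its apex at the bottom carries a barred reduced word of $w_0$.

### 5.2. Diagrams

We enlarge this class of matrices so that it is closed under cutting. A *diagram* $\mathcal D$ on $\Sigma$ consists of the data above together with an arbitrary word on each edge, boundary edges included.

Thicken each edge to a strip, drawn vertically, and let the levels of its word run across the strip. We regard barred letters as lying at the top end of the edge and unbarred letters as lying at the bottom end. Amalgamate all triangles and strips. A vertex is frozen if it reaches the outer side of a boundary strip. Let $B(\mathcal D)$ be the matrix on the remaining vertices. Its entries are integers, because half-integral contributions occur in pairs, one at each end of an overlap of two segments.

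If all strips are empty, $B(\mathcal D)$ is the matrix $B$ of Theorem A.

Mutation at an interior vertex $c$ of a piece commutes with gluing, provided no vertex $u$ with $b_{uc}>0$ is identified with a vertex $u'$ with $b_{u'c}<0$. This is immediate from the mutation formula. Since there are no punctures, the three sides of a triangle are distinct edges. So (GS) lets us change the apex and word of any triangle by mutations of $B(\mathcal D)$.

We have two further moves.

**Push.** Take the letter of a strip that is nearest to an adjacent triangle. Choose the apex of the triangle at the end of the edge where that letter lies, and draw it at the top. The letter is then barred, while the word of the triangle is unbarred. By Lemma 3.1 we can swap the letter through the whole triangle, into the strip on the other side of the apex. Repeating this empties any given strip into the other two sides of an adjacent triangle.

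**Flip.** Suppose the diagonal of a quadrilateral has an empty strip. Choose the bases of its two triangles to be opposite sides, drawn at the bottom and top. The quadrilateral then carries a word $\mathbf i\,\bar{\mathbf j}$ or $\bar{\mathbf j}\,\mathbf i$. Swaps turn one into the other, and this flips the diagonal. By Lemma 3.1, the entries between base vertices do not change.

These swaps commute with gluing. Adjacent sides of the quadrilateral are distinct edges, again because there are no punctures. If the left and right sides are the same edge, orientability forces the identification to preserve levels. If the top and bottom are the same edge, extra vertices are identified only with extra vertices. By (5), neither case identifies neighbours of opposite signs.

Any two ideal triangulations are related by flips [H]. Emptying the diagonal before each flip gives the following.

**Lemma 5.1.** *For every diagram $\mathcal D$ and every ideal triangulation of $\Sigma$, some diagram $\mathcal D'$ on that triangulation has $B(\mathcal D')$ mutation equivalent to $B(\mathcal D)$.* ∎

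### 5.3. Cutting

**Theorem 5.2.** *If $\Sigma$ has at least two marked points, then $B(\mathcal D)$ is good for every diagram $\mathcal D$ on $\Sigma$.*

*Proof.* We use induction on the first Betti number of $\Sigma$.

Suppose first that $\Sigma$ is a disc. By Lemma 5.1 we may use the fan triangulation at a marked point $P$. In each triangle, push all letters off the side opposite $P$. Then place all apexes at $P$. The diagram is now a single word $\mathbf s$, with its end segments and all extra vertices frozen. So $B(\mathcal D)=B(\mathbf s)$, which is good by Corollary 3.3.

Now suppose that $\Sigma$ is not a disc.

*Step 1: find a copy of the seed of $G$.* There is a nonseparating simple arc joining interior points of two distinct boundary edges $E$ and $E'$. If there are several boundary components, join two of them. Otherwise the genus is positive and there are at least two boundary edges, and we take an arc over a handle.

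Widen the arc to a quadrilateral with bottom $E$ and top $E'$. Its left and right sides are nonseparating, so they are interior edges. They may be the same edge. Draw the diagonal from the top left to the bottom right, and extend to a triangulation. By Lemma 5.1 we may assume that $\mathcal D$ uses this triangulation. Let $\tau$ and $\tau'$ be the triangles containing $E$ and $E'$.

Push all letters off $E$ and $E'$. On the diagonal, swap the barred letters to the left of the unbarred ones. Push the barred letters through $\tau$ and the unbarred letters through $\tau'$. They land on the left and right sides, so $E$, $E'$ and the diagonal now have empty strips.

Take $E$ and $E'$ as the bases. The quadrilateral then carries a double reduced word $\mathbf i\,\bar{\mathbf j}$, and all its extra vertices are frozen.

Let $\mathsf s$ be the Berenstein–Zelevinsky seed of this word. Its principal part is connected, since $G$ is simple. Let $\mathsf s^\sharp$ be any classical or quantum seed with principal part $B(\mathcal D)$ and invertible frozen variables. Let $\pi$ send each segment of the word to its vertex in $\mathcal D$. Only letters of the quadrilateral contribute to the column of an inner segment, so (3) holds.

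*Step 2: the freezings.* For each $w\in W$, choose a reduced word $\mathbf j'\mathbf j''$ of $w_0$ such that $\mathbf j'$ is a reduced word of $w$. By (G1), mutations inside $\tau'$ change the word of the quadrilateral to
$$\mathbf i\ \bar{\mathbf j}'\ \big|\ \bar{\mathbf j}''.$$
Let $S_w$ be the section at the bar. For the group, the product of its variables is $\Delta_{w\rho,\rho}$. Let $\delta_w^\sharp$ be the corresponding product for the surface.

Remove the triangle $\tau'$ from $\Sigma$, so that its two interior sides become boundary edges. Topologically, the resulting surface $\Sigma'$ is $\Sigma$ cut along a nonseparating arc. It is connected, its first Betti number is one smaller, and it has one more boundary edge.

Add the words $\bar{\mathbf j}'$ and $\bar{\mathbf j}''$ to the outer sides of the strips on the two new boundary edges. This defines a diagram $\mathcal D_w$ on $\Sigma'$. The segments reaching the new boundary are exactly those of $S_w$, and the base vertices of $\tau'$ were already frozen. Hence deleting $S_w$ from the mutated matrix leaves $B(\mathcal D_w)$. This matrix is good by induction.

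*Step 3: the partition of unity.* By Theorem B and (G3), a finite set $\mathcal X$ of cluster variables generates $\mathcal O$. By (1), for every $n$ we can write $1$ as an $\mathbb A$-linear combination of products
$$y_1\cdots y_p\,\Delta_{w\rho,\rho}^n,\qquad y_1,\dots,y_p\in\mathcal X,\quad w\in W.$$
Lemma 2.2 gives $1\in\sum_wR\,(\delta_w^\sharp)^n$, where $R$ is generated by $R_0$ and the counterparts of the elements of $\mathcal X$. This is a finitely generated subalgebra of the cluster algebra of $\mathsf s^\sharp$, and it does not depend on $n$.

By Lemma 2.1, $B(\mathcal D)$ is good. ∎

**Proof of Theorem A.** Theorem 5.2, applied with all strips empty, gives everything except the statement about $q^{1/2}=1$.

In every seed, specialization sends quantum cluster variables to the corresponding classical ones. So it maps $\mathscr A$ onto the classical cluster algebra, and this map does not depend on the seed. An element $f$ of its kernel is therefore divisible by $q^{1/2}-1$ in every quantum torus. Hence $f/(q^{1/2}-1)\in\mathscr U=\mathscr A$. ∎
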